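\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\G{\mathcal G}
\def\n{\mathfrak n}
\def\bZ{\mathbf Z}
\def\bC{\mathbf C}
\def\d{\partial}
\def\eps{\varepsilon}
\def\irr{\operatorname{irr}}
\def\aut{\operatorname{aut}}
\def\id{\operatorname{id}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[The Poincar\'e problem at points of infinite type]{Infinitesimal symmetries and the Poincar\'e problem at points of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give the biholomorphic classification, within a formal class, of holomorphically nondegenerate real-analytic hypersurfaces of infinite type in $\C^N$. The infinitesimal symmetries defined on sectors correspond to the solutions of a linear differential equation. We prove that the invariants lost in the formal classification form an explicit finite-dimensional orbit space, whose dimension is the irregularity of this equation. This yields a necessary and sufficient condition for the convergence of formal equivalences. It also shows, in every dimension, that formal equivalence implies smooth CR equivalence, and that formal equivalences of algebraic hypersurfaces converge. Weakly pseudoconvex hypersurfaces can have arbitrarily large irregularity.
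\end{abstract}

\maketitle

\section{Introduction}

The local equivalence problem for real hypersurfaces in $\C^N$ was raised by Poincar\'e in 1907. In the Levi nondegenerate case it was settled by Cartan, Tanaka, Chern and Moser \cite{CM}. Most work on degenerate points has followed the formal method of Moser, see the survey \cite{KKZ}. Kol\'a\v r \cite{K} found a formal normal form for finite type hypersurfaces in $\C^2$, and Kol\'a\v r, Meylan and Zaitsev \cite{KMZ} extended the Chern--Moser operator to finite multitype. As a step towards the equivalence problem, Kim and Kol\'a\v r \cite{KK} studied its kernel, the algebra of infinitesimal symmetries, for weakly pseudoconvex models.

At points of finite type the formal method loses nothing. There, every formal equivalence between holomorphically nondegenerate real-analytic hypersurfaces converges, by a theorem of Mir \cite{Mir} extending \cite{BER00}.

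At points of infinite type this is false. Kossovskiy and Shafikov \cite{KS} found hypersurfaces in $\C^2$ which are formally, but not biholomorphically, equivalent. Kossovskiy, Lamel and Stolovitch \cite{KLS} then proved, by means of multisummability, that formally equivalent hypersurfaces in $\C^2$ are smoothly CR equivalent. Ebenfelt, Kossovskiy and Lamel \cite{EKL} constructed formal and smooth normal forms in $\C^2$, and proved convergence under a Fuchsian condition. To our knowledge, the missing holomorphic invariants have not been determined in general even in $\C^2$, and the theorem of \cite{KLS} has not been extended to higher dimensions. In this paper we do both. The answer is expressed in terms of infinitesimal symmetries.

Throughout, $M$ is a germ at $0$ of a holomorphically nondegenerate real-analytic hypersurface in $\C^N$, $N=n+1\ge2$. For $N=2$ this excludes only the Levi flat germ. If $M$ is of infinite type, then in normal coordinates $(z,w)\in\C^n\times\C$ it is given by
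\begin{equation}\label{M}
\bar w=w+w^mS(z,w,\bar z),\qquad m\ge1,\quad S(z,0,\bar z)\not\equiv0 .
\end{equation}
Consider the complexified infinitesimal automorphisms of $M$ which are defined for small $z$ and for $w$ in a sector. We will show that they correspond to the solutions of a meromorphic linear system $y'=A(w)y$. These solutions grow like $e^{q_1},\dots,e^{q_s}$, where the $q_i$ are polynomials in a root of $1/w$. We call
\[
\irr(M)=\sum_{i=1}^s\deg_{1/w}q_i
\]
the \emph{irregularity} of $M$. The symmetries which are flat near the direction $\arg w=\theta$ form a nilpotent Lie algebra $\n_\theta$. For $\theta=0,\pi$ it has a real form $\n_\theta^\R$.

Choose $0=\theta_0<\dots<\theta_p=\pi$ so that $\n_\theta$ is constant on each arc $I_j=(\theta_j,\theta_{j+1})$, and put
\[
\bZ=\prod_{j=0}^{p-1}\exp\n(I_j),\qquad
\bC=\exp\n_0^\R\times\prod_{j=1}^{p-1}\exp\n_{\theta_j}\times\exp\n_\pi^\R .
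\]
The group $\bC$ acts on $\bZ$ by $(g_j)\mapsto(c_j^{-1}g_jc_{j+1})$.

A \emph{marked hypersurface} is a real-analytic germ $M'$ together with a formal equivalence $\hat H'\colon M\to M'$. Two of them, $(M',\hat H')$ and $(M'',\hat H'')$, are \emph{equivalent} if $\hat H''\circ(\hat H')^{-1}$ converges. We can now state the main results.

\begin{theorem}\label{T1}
Let $M$ be of infinite type. The Stokes data defined in Section 6 give a bijection from the set of equivalence classes of marked hypersurfaces onto $\bZ/\bC$. The action of $\bC$ on $\bZ$ is free, and
\[
\dim_\R\bZ-\dim_\R\bC=\irr(M).
\]
\end{theorem}

The formal stability group of $M$ acts on $\bZ/\bC$ by changing the marking. Its orbits are exactly the biholomorphic classes contained in the formal class of $M$. Hence the holomorphic problem is reduced to the formal one, which we do not treat here, and finitely many further invariants.

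\begin{theorem}\label{T2}
Let $M$ be of infinite type. All formal equivalences from $M$ to real-analytic hypersurfaces converge if and only if $\irr(M)=0$. Moreover, for every $Z\in M$ close to $0$ with $w\neq0$,
\[
\irr(M)\le(m-1)\dim\aut(M,Z),
\]
where $\aut(M,Z)$ is the algebra of all germs at $Z$ of infinitesimal automorphisms of $M$.
\end{theorem}

In particular, divergence requires symmetries at the generic points of $M$. It also requires $m\ge2$; for the case $m=1$ compare Juhlin and Lamel \cite{JL}. If $M$ is generically Levi nondegenerate, then $\irr(M)\le(m-1)(n^2+4n+3)$ by \cite{CM}.

The next two statements were proved for $N=2$ in \cite{KLS}. They make no assumption on the type.

\begin{theorem}\label{T3}
Every formal equivalence from $M$ to a real-analytic hypersurface $M'$ is the Taylor series of a germ of a $C^\infty$ CR diffeomorphism $M\to M'$.
\end{theorem}

\begin{corollary}\label{C4}
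Every formal equivalence between holomorphically nondegenerate real-algebraic hypersurfaces in $\C^N$ converges.
\end{corollary}

Pseudoconvexity does not remove the new invariants. For every $n\geq1$ and every odd $k$ we exhibit a weakly pseudoconvex $M\subset\C^{n+1}$ with $\irr(M)=(4n+2)k$.

The use of multisummability for CR maps is due to \cite{KLS}, and reflection identities are used in the usual way \cite{BER}. Theorem \ref{T1} is modelled on the Malgrange--Sibuya classification of linear systems \cite{Si} and on the work of Martinet and Ramis, and the gluing in Lemma \ref{real} follows Malgrange \cite{Ma}. The main new steps are the reduction to an ordinary differential equation at an arbitrarily degenerate point, and the proof that every flat automorphism is the flow of a flat symmetry.

Section 2 fixes the notation and lists the results which we quote. Section 3 constructs the equation for symmetries. In Section 4 we sum formal equivalences on sectors, and in Section 5 we describe the ambiguity of these sums. Section 6 introduces the Stokes data, and Section 7 contains the examples. The main results are proved in Section 8.

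\section{Preliminaries}

We write $Z=(z,w)$, $\zeta=(\chi,\tau)$ and $\bar a(Z)=\overline{a(\bar Z)}$. The collection of all partial derivatives of $a$ of order at most $b$ is denoted by $j^ba$. Until Section 8, $M$ is of infinite type.

In normal coordinates \cite{BER}, $M$ is given by $\bar w=R(Z,\bar z)$, where
\[
R(z,w,0)=R(0,w,\chi)=w,\qquad R=w+w^mS
\]
as in \eqref{M}. The complexification $\M$ of $M$ is the zero set of each of the functions
\[
\rho=R(Z,\chi)-\tau,\qquad\tilde\rho=\bar R(\zeta,z)-w .
\]
Holomorphic nondegeneracy means that there are multiindices $\beta_1,\dots,\beta_N$ such that
\begin{equation}\label{Delta}
\Delta(Z,\chi)=\det\big(\d_\chi^{\beta_i}\d_{Z_k}R\big)\quad\text{satisfies}\quad\Delta(Z,0)\not\equiv0 .
\end{equation}
Equivalently, $R_Z\,v=0$ has no nonzero formal solution $v(Z)$.

Let $M'$ be a second hypersurface, with $R',\rho',\M'$ defined in the same way. A pair of maps $h=(H,\tilde H)$ sends $\M$ into $\M'$ if
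\begin{equation}\label{E}
\rho'\big(H(Z),\tilde H(\chi,R(Z,\chi))\big)=0 .
\end{equation}
A \emph{formal equivalence} is an invertible formal map $\hat H=(\hat F,\hat G)$, $\hat H(0)=0$, such that $\hat h=(\hat H,\bar{\hat H})$ satisfies \eqref{E}. If $M'$ is in normal coordinates, then \eqref{E} gives $\hat G(z,0)=0$, $R'(z,0,\chi)=0$ and $\hat G_w(0)\in\R$. After a linear change of coordinates in the target we may therefore assume, and always will, that
\[
d\hat H(0)=\id,\qquad\hat G(z,0)=0,\qquad R'(z,0,\chi)=0 .
\]
The target coordinates need no longer be normal.

\begin{definition}
A \emph{sectorial germ} at the direction $\theta$ is represented by a holomorphic function on $B\times V$ which has an asymptotic expansion $\sum a_j(z)w^j$, uniformly in $z\in B$. Here $B\subset\C^n$ is a polydisc centered at $0$, $V=\{0<|w|<r,\ |\arg w-\theta|<\eps\}$, and both may be shrunk. The germ is \emph{flat} if all $a_j$ vanish.

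A \emph{sectorial map} is a map $(F,G)$ with sectorial components, whose expansion is tangent to the identity at $0$ and satisfies $G(z,0)=0$. A \emph{sectorial equivalence} is a pair of sectorial maps satisfying \eqref{E}.
\end{definition}

A sectorial map is the restriction of a smooth local diffeomorphism which changes $\arg w$ by $O(|Z|)$. Hence sectorial maps at $\theta$ form a group. Since $R/w=1+O(|z||\chi|)$, equation \eqref{E} makes sense for them. If $h$ is a sectorial equivalence at $\theta$, then
\[
\sigma h=(\bar{\tilde H},\bar H)
\]
is one at $-\theta$. For $\theta=0,\pi$ we call $h$ \emph{real} if $\sigma h=h$.

Suppose that sectorial germs are given at all directions and agree at nearby directions. Then they define a bounded holomorphic function on some $B\times\{0<|w|<r\}$, so their common expansion converges. We call this the \emph{gluing principle}.

Let $K$ be the field of convergent Laurent series in $w$. Besides Artin's approximation theorem \cite{A} and the Newlander--Nirenberg theorem, we use three known results.

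\smallskip
\noindent\textbf{(W)} \emph{Weierstrass division} \cite[Section 6.1]{Ho}. Let $d(z,w)$ be convergent, with $d(0,\dots,0,z_n,0)\not\equiv0$. There are arbitrarily small polydiscs $B$, which we call \emph{admissible}, on which the quotient $Qf$ of the division of $f$ by $d(\cdot,w)$ is a bounded linear operator in the supremum norm. It is uniformly bounded and holomorphic for small $w$. It satisfies $Q(df)=f$, and agrees with the division of germs and of formal series.

\smallskip
\noindent\textbf{(HT)} \emph{The Hukuhara--Turrittin theorem} \cite{Ba,Si}. A system $y'=Ay$ of rank $s$ over $K$ has exponents $q_1,\dots,q_s\in w^{-1/e}\C[w^{-1/e}]$, which are permuted by monodromy. Near every direction it has a fundamental matrix $U\operatorname{diag}(e^{q_i})$ with $U^{\pm1}=O(|w|^{-c})$. For each $i$ it has a nonzero formal solution $e^{q_i}w^\lambda\hat y$ with $\hat y\in\C((w^{1/e}))^s$.

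\smallskip
\noindent\textbf{(B)} \emph{Braaksma's theorem} \cite{Br}. A formal solution $\hat y\in(w\C[[w]])^s$ of $w^ky'=f(w,y)$, with $f$ convergent, is multisummable in all but finitely many directions. We need only the following standard properties of multisummation \cite{MR,Ba}. The series summable with given levels in a direction $\theta$ form a differential algebra containing $\C\{w\}$. It is closed under division by $w$, when possible, and under substitution into convergent series, and summation commutes with these operations. The sum is asymptotic to the series on a sector bisected by $\theta$, whose opening is bounded below in terms of the levels.

\section{Infinitesimal symmetries}

For a pair $x=(X(Z),\tilde X(\zeta))$ of $\C^N$-valued functions put
\[
Lx=(\rho_ZX+\rho_\zeta\tilde X)|_{\tau=R(Z,\chi)},\qquad
\tilde Lx=(\tilde\rho_ZX+\tilde\rho_\zeta\tilde X)|_{w=\bar R(\zeta,z)} .
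\]
The equations $Lx=0$ and $\tilde Lx=0$ are equivalent, and both say that $x$ is tangent to $\M$. Their solutions will be called \emph{symmetries}. Symmetries with $\tilde X=\bar X$ are the infinitesimal automorphisms of $M$.

Let $b=\max|\beta_i|$. Applying $\d_\chi^{\beta_i}$ to $Lx$ and using Cramer's rule, we obtain
\begin{equation}\label{cramer}
\Delta(Z,\chi)X(Z)=E_1(Z,\chi)\,j^b\tilde X(\chi,R)+E_2(Z,\chi)\big(\d_\chi^{\beta_i}Lx\big)_i
\end{equation}
with convergent matrices $E_1,E_2$. A conjugate identity expresses $\bar\Delta\tilde X$ through $j^bX$ and $\tilde Lx$.

We first work at the generic point of the $w$-axis. Let $\mathbb F\supset K$ be a field. Replace $w$ by $w+\eps$ and $\tau$ by $w+\eta$, and expand the coefficients of $L$ in $z,\chi,\eps$. A \emph{formal symmetry over $\mathbb F$} is a solution $X\in\mathbb F[[z,\eps]]^N$, $\tilde X\in\mathbb F[[\chi,\eta]]^N$ of the resulting equation.

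\begin{lemma}\label{fin}
The formal symmetries over $\mathbb F$ form a finite-dimensional $\mathbb F$-vector space.
\end{lemma}

\begin{proof}
Suppose that $X$ vanishes to order $k$ at the origin. At $z=0$ we have $\eps=\eta$, and the conjugate of \eqref{cramer} shows that $\eta^{k-b}$ divides $\bar\Delta(\chi,w+\eta,0)\tilde X$. By \eqref{Delta}, $\eta$ does not divide the first factor. Hence $\eta^{k-b}$ divides $\tilde X$.

Put $R^*=R(z,w+\eps,\chi)-w$. Its linear part is $\eps$, so it is a prime element of $\mathbb F[[z,\eps,\chi]]$. By \eqref{cramer}, $(R^*)^{k-2b}$ divides $\Delta X$.

We claim that $R^*$ divides no nonzero series $a(z,\eps)$. The solution $\eps=\varphi(z,\chi)$ of $R^*=0$ satisfies $\varphi(z,0)=0$, and $\varphi\neq0$ because $S\ne0$. If $a=a_j(z)\eps^j+O(\eps^{j+1})$ with $a_j\neq0$, then
\[
a(z,\varphi)=\varphi^j\big(a_j(z)+O(\chi)\big)\neq0,
\]
which proves the claim.

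Thus, if $X\ne0$, then $(R^*)^{k-2b}$ divides the fixed nonzero series $\Delta$. This bounds $k$. If $X=0$, then $\tilde X=0$ by the first step. Hence a formal symmetry is determined by a jet of $X$ of fixed order.
\end{proof}

Write $\Delta(Z,0)=w^\kappa\Delta_1(Z)$ with $\Delta_1(z,0)\not\equiv0$. After a linear change of $z$, (W) applies to $\Delta_1$. Let $B$ be admissible, and let $x$ be holomorphic near $\bar B\times V$, where $V$ is a sector or a disc in a small punctured neighbourhood of $w=0$. Then $Lx$ is defined for $\chi$ near $0$, and $\tilde Lx$ for $z$ near $0$. For an integer $b'\ge b$, to be fixed below, put
\[
\ell(w)=\sum_{|\beta|\le b'}\Big(\sup_{z\in B}|\d_\chi^\beta Lx(z,w,0)|+\sup_{\chi\in B}|\d_z^\beta\tilde Lx(\chi,w,0)|\Big).
\]
Let $u(w)=j^bx(0,w)$. Set $\chi=0$ in \eqref{cramer} and $z=0$ in its conjugate, and apply (W). We obtain matrices $P,\tilde P$, independent of $x$ and $B$, such that $w^\kappa P$ and $\tau^\kappa\tilde P$ are convergent and
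\begin{equation}\label{xu}
\sup_B|x-x_u|(\cdot,w)\le C|w|^{-\kappa}\ell(w),\qquad x_u:=\big(P(Z)u(w),\tilde P(\zeta)u(\tau)\big).
\end{equation}

\begin{proposition}\label{ode}
There are matrices $A,T$ over $K$ and a linear differential operator $Y$ over $K$ with the following properties. Put $y[x]=Y\big(j^bx(0,\cdot)\big)$.
\begin{enumerate}
\item The map $x\mapsto y[x]$ is a bijection from the symmetries on $B\times V$ onto the solutions of $y'=Ay$ on $V$. Its inverse is $y\mapsto x_{Ty}$.
\item Let $a\ge2$ be at least the order of the pole of $A$. For small $w_0\ne0$ put
\[
D_t=\{|w-w_0|<t|w_0|^a\},\qquad\|x\|_t=\sup_{B\times D_t}|x| .
\]
There are $b'$ and $c$ such that every $x$ holomorphic near $\bar B\times D_1$ with $y[x](w_0)=0$ satisfies
\[
\|x\|_t\le|w_0|^{-c}(t'-t)^{-c}\sup_{D_{t'}}\ell,\qquad0<t<t'\le1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the following system $\Sigma$ for an unknown vector function $u(w)$:
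\begin{itemize}
\item[(i)] all Taylor coefficients of $Lx_u$ with respect to $(z,\chi)$ at $z=\chi=0$ vanish;
\item[(ii)] $j^bx_u(0,w)=u(w)$.
\end{itemize}
It consists of linear ordinary differential equations over $K$, since $R=w$ at $z=\chi=0$. By \eqref{xu}, its solutions correspond bijectively to symmetries.

Let $\mathcal E$ be the $K$-vector space spanned by the components of $u,u',u'',\dots$, modulo the equations of $\Sigma$ and their derivatives. A linear functional $\lambda$ on $\mathcal E$ defines a series $u^*=\sum\lambda(u^{(j)})\eps^j/j!$ which solves $\Sigma$ at $w+\eps$. Thus $x_{u^*}$ is a formal symmetry over $K$, and it determines $\lambda$ by (ii). By Lemma \ref{fin}, $s=\dim\mathcal E$ is finite.

Choose a basis $y=Yu$ of $\mathcal E$. Then $u=Ty$ and $y'=Ay$ in $\mathcal E$, for some $T$ and $A$. Conversely, substitute $u=Ty$ into an equation of $\Sigma$, or into $Yu-y$, and reduce by $y'=Ay$. The result is a $K$-linear combination of the basis which vanishes in $\mathcal E$, hence it is zero. This proves (1).

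The identities $u=Ty$ and $y'=Ay$ follow from finitely many equations of $\Sigma$ and their derivatives. Let $b'\geq b$ exceed the orders of the Taylor coefficients involved. For arbitrary $x$ put $u=j^bx(0,\cdot)$, $y=y[x]$ and $r=x-x_u$. The errors in these equations are Taylor coefficients of $Lx-Lr$ and derivatives of $r$. By \eqref{xu} and the Cauchy estimates,
\[
|u-Ty|+|y'-Ay|\le|w_0|^{-c}(t'-t)^{-c}\sup_{D_{t'}}\ell\quad\text{on }D_t .
\]
The quantity $|w_0|^a|A|$ is bounded on $D_1$. If $y(w_0)=0$, Gronwall's inequality therefore gives the same bound for $y$, with a larger $c$. Since $x=x_{Ty}+x_{u-Ty}+r$, we obtain (2).
\end{proof}

By (1), every symmetry extends to a fixed polydisc in $z$ and continues analytically in $w$. We also note the estimates
\begin{equation}\label{comp}
|y[x](w_0)|\le|w_0|^{-c}\|x\|_1,\qquad\|x\|_4\le|w_0|^{-c}|y[x](w_0)| .
\end{equation}
The first holds for every holomorphic $x$, by the Cauchy estimates. The second holds for symmetries, by (1) and Gronwall's inequality.

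\begin{definition}
Let $q_1,\dots,q_s$ be the exponents of $y'=Ay$, and put $\irr(M)=\sum\deg_{1/w}q_i$, where $\deg0=0$. We denote by $\n$ the sheaf of flat symmetries on the circle of directions.
\end{definition}

By \eqref{comp}, a symmetry $x$ is flat if and only if $y[x]$ is. By (HT), $\dim\n_\theta$ is the number of $q_i$ whose leading term has negative real part in the direction $\theta$. Moreover, $\n$ is locally constant outside finitely many directions. The involution $\sigma x=(\bar{\tilde X},\bar X)$ maps $\n_\theta$ antilinearly onto $\n_{-\theta}$. Its fixed points at $\theta=0,\pi$ form the real algebras $\n_\theta^\R$.

\begin{lemma}\label{nil}
The Lie algebra $\n_\theta$ is nilpotent.
\end{lemma}

\begin{proof}
By \eqref{comp} and the Cauchy estimates, any two symmetries satisfy
\[
\big|y\big[[x,x']\big](w)\big|\le|w|^{-c}\,|y[x](w)|\,|y[x'](w)| .
\]
If $x$ is flat and $[x,x']=\lambda x'$ with $x'\ne0$, this forces $\lambda=0$. Now apply Engel's theorem.
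\end{proof}

\begin{lemma}\label{deg}
Every exponent $q$ satisfies $\deg_{1/w}q\le m-1$.
\end{lemma}

\begin{proof}
Let $q\ne0$, and take a formal solution $y=e^qw^\lambda\hat y$ as in (HT). Then $x_{Ty}$ has the form $(e^{q(w)}w^\lambda X_0,\ e^{q(\tau)}\tau^\lambda\tilde X_0)$. Expanded in $(z,\chi)$, the equation $Lx_{Ty}=0$ reads
\[
\alpha=e^{q(R)-q(w)}\gamma,\qquad\alpha=R_ZX_0,\quad\gamma=-(R/w)^\lambda\rho_\zeta\tilde X_0(\chi,R).
\]
Both $\alpha$ and $\gamma$ lie in the integral domain $\C[[z,\chi]]((w^{1/e}))$. If they vanished, then $X_0=0$ by \eqref{Delta}, and $\tilde X_0=0$ by the conjugate of \eqref{cramer}. This is impossible, since $y\neq0$.

Logarithmic differentiation gives
\[
\alpha\gamma\,q'(R)R_{\chi_i}=\gamma\,\d_{\chi_i}\alpha-\alpha\,\d_{\chi_i}\gamma .
\]
Differentiation in $\chi_i$ does not lower the order in $w$. Hence $q'(R)R_{\chi_i}$ has nonnegative order in $w$. Since $S(z,0,\chi)\not\equiv0=S(z,0,0)$, for some $i$ this order equals $m-1-\deg_{1/w}q$.
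\end{proof}

\section{Formal equivalences}

In this section we prove the following result.

\begin{theorem}\label{sect}
Let $\hat H\colon M\to M'$ be a formal equivalence. At every direction there is a sectorial equivalence whose expansion is $\hat h=(\hat H,\bar{\hat H})$.
\end{theorem}

We will use a consequence of the chain rule. Since $\rho'\circ\hat h$ is a unit times $\rho$, every pair $(v(Z),\tilde v(\zeta))$ satisfies
\begin{equation}\label{chain}
\rho'_Z(\hat h)\,v+\rho'_\zeta(\hat h)\,\tilde v=0\ \text{ on }\M
\quad\Longleftrightarrow\quad L\big((d\hat h)^{-1}(v,\tilde v)\big)=0 .
\end{equation}

\begin{lemma}\label{par}
There is a convergent map $\Theta$ such that $\hat H(Z)=\Theta(Z,\hat\mu(w))$. Here $\hat\mu(0)=0$, and $\hat\mu$ is obtained from $\Lambda(w)=j^{b_1}\bar{\hat H}(0,w)$, for some $b_1$, by subtracting a polynomial and dividing by a power of $w$.
\end{lemma}

\begin{proof}
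Apply $\d_\chi^\beta$ to \eqref{E} and set $\chi=0$. This gives an equation in $Z$, $\hat H(Z)$ and $j^{|\beta|}\bar{\hat H}(0,w)$. Its gradient with respect to $\hat H$ is the $\chi$-derivative of order $\beta$ of $\rho'_Z(\hat h)|_{\M}$ at $\chi=0$. These gradients have generic rank $N$, by \eqref{chain} with $\tilde v=0$ and holomorphic nondegeneracy. So we can select $N$ of the equations,
\[
\Phi\big(Z,\Lambda(w),\hat H(Z)\big)=0,
\]
with $\Phi(Z,\lambda,Z')$ convergent near $(0,\Lambda(0),0)$ and
\[
\det\Phi_{Z'}(Z,\Lambda,\hat H)=w^\nu\big(d(z)+O(w)\big),\qquad d\not\equiv0 .
\]

We first show that each coefficient of $\hat H=\sum H_j(z)w^j$ converges. Fix $k>\nu$. Modulo $w^k$ we may replace $\Lambda$ by a polynomial, and then $\Phi\equiv0$ is an analytic system for $H_0,\dots,H_{k-1}$. By Artin's theorem it has a convergent solution $H^*$, which agrees with the given one to as high an order in $z$ as we wish. Subtracting the two systems gives $J(H^*-\hat H)\equiv0$ modulo $w^k$. The formal matrix $J$ agrees with $\Phi_{Z'}(Z,\Lambda,\hat H)$ modulo $w^k$ to high order in $z$. Hence the coefficient of $w^\nu$ in $\det J$ is nonzero, and $H^*\equiv\hat H$ modulo $w^{k-\nu}$. As $k$ is arbitrary, all $H_j$ converge, and so does $d$.

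Let $H^0$ and $\Lambda^0$ be the truncations of $\hat H$ and $\Lambda$ at degree $2\nu+2$ in $w$. Write
\[
\hat H=H^0+w^{\nu+1}\hat v,\qquad\Lambda=\Lambda^0+w^{2\nu+2}\hat\mu .
\]
Both $\hat v$ and $\hat\mu$ are divisible by $w$. By Taylor's formula,
\[
\Phi(Z,\Lambda^0+w^{2\nu+2}\mu,H^0+w^{\nu+1}v)=w^{\nu+1}J^0v+w^{2\nu+2}E(Z,\mu,v),
\]
where $J^0=\Phi_{Z'}(Z,\Lambda^0,H^0)$ and $E$ is convergent. Multiply by the adjugate of $J^0$ and divide by $w^{2\nu+1}$. We obtain $d(z)\hat v=wE'(Z,\hat\mu,\hat v)$ with $E'$ convergent.

Let $Q$ be the quotient operator (W) for $d$, in suitable linear coordinates $z$. Then $\hat v$ solves
\[
v=w\,QE'(\cdot,w,\mu,v)
\]
with $\mu=\hat\mu(w)$. Apply the implicit function theorem in the space of bounded holomorphic functions on a small admissible polydisc. It gives a solution $v=\Theta_1(z,w,\mu)$, holomorphic near the origin. For $\mu=\hat\mu(w)$ the equation determines its formal solution recursively in powers of $w$. Hence $\hat v=\Theta_1(Z,\hat\mu(w))$, and we take $\Theta=H^0+w^{\nu+1}\Theta_1$.
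\end{proof}

\begin{lemma}\label{sum}
The vector $\Gamma(w)=j^{b_1}\hat h(0,w)$ is multisummable in all but finitely many directions.
\end{lemma}

\begin{proof}
Let $\mathbb F_0\subset\C((w))$ be the fraction field of the ring of all series $a(w,\hat h(0,w))$ with $a$ convergent. Let $\mathbb F\subset\C((w))$ be generated over $\mathbb F_0$ by the components of all derivatives $\d^\gamma\hat h(0,w)$. We claim that $\mathbb F$ has finite transcendence degree over $\mathbb F_0$.

Expand \eqref{E} at the generic point of the axis, as in Section 3. It becomes an identity for
\[
h^*=\big(\hat H(z,w+\eps),\ \bar{\hat H}(\chi,w+\eta)\big).
\]
The coefficients of $h^*$ generate $\mathbb F$. Its constant terms, the coefficients of $R$, and the Taylor coefficients of $\rho'$ at $\hat h(0,w)$ all lie in $\mathbb F_0$.

Let $\delta$ be a derivation of $\mathbb F$ over $\mathbb F_0$, and apply it to the coefficients of this identity. By \eqref{chain}, which holds equally for $h^*$, the pair $(dh^*)^{-1}\delta h^*$ is a formal symmetry over $\mathbb F$. It depends $\mathbb F$-linearly on $\delta$ and determines $\delta$. By Lemma \ref{fin}, the derivations form a finite-dimensional space. In characteristic zero this proves the claim.

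Put $\mathbb F_r=\mathbb F_0(\Gamma,\Gamma',\dots,\Gamma^{(r)})$ for $r\geq1$. Differentiation maps $\mathbb F_{r-1}$ into $\mathbb F_r$. By the claim, $\Gamma^{(r)}$ is algebraic over $\mathbb F_{r-1}$ for some $r\ge2$. Differentiating the minimal polynomials of its components, we find that $\Gamma^{(r+1)}$ has components in $\mathbb F_r$. Hence $W=(\Gamma,\dots,\Gamma^{(r)})$ solves a system
\[
g(w,W)\,W'=f(w,W),
\]
where $f$ and the scalar function $g$ converge near $(0,W(0))$, and $g(w,W(w))$ has some finite order $l$.

Let $W_k$ be the Taylor polynomial of $W$ of degree $k>l$, and substitute $W=W_k+w^ky$. Then $g$ becomes $w^l$ times a unit of $\C\{w,y\}$. The system takes the form $w^{k+l}y'=f_1(w,y)$ with $f_1$ convergent, and (B) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sect}]
By Lemmas \ref{par} and \ref{sum}, $\hat\mu$ and $\bar{\hat\mu}$ are multisummable in directions arbitrarily close to a given $\theta$. Let $\mu$ and $\tilde\mu$ be their sums in one such direction, chosen so close to $\theta$ that the sums are sectorial at $\theta$. Put
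\[
H(Z)=\Theta(Z,\mu(w)),\qquad\tilde H(\zeta)=\bar\Theta(\zeta,\tilde\mu(\tau)).
\]
These are sectorial maps with the required expansions.

Consider a Taylor coefficient of the left side of \eqref{E} with respect to $(z,\chi)$ at $z=\chi=0$. It is a polynomial in finitely many derivatives of $\tilde\mu(w)$, whose coefficients are convergent series in $(w,\mu(w),\tilde\mu(w))$. The same expression in $\hat\mu,\bar{\hat\mu}$ vanishes. Since summation commutes with the operations involved, the coefficient is zero. Hence \eqref{E} holds.
\end{proof}

\section{Flat automorphisms}

Let $\G$ be the sheaf of groups of sectorial equivalences $g\colon M\to M$ for which $g-\id$ is flat. Two sectorial equivalences $M\to M'$ with the same expansion differ by a unique element of $\G_\theta$. In this section we compute $\G$. We keep the notation of Proposition \ref{ode}, and $c$ denotes an exponent which may increase from line to line.

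\begin{lemma}\label{uniq}
There is $c_1$ with the following property for small $w_0\neq0$. Let $x$ be holomorphic near $\bar B\times D_1$, and let $\id+x$ preserve $\M$ near $z=\chi=0$. If $\|x\|_1\le|w_0|^{c_1}$ and $y[x](w_0)=0$, then $x=0$.
\end{lemma}

\begin{proof}
Let $t<t'\le1$, $z\in B$ and $w\in D_t$. If $|\chi|$ is less than a small multiple of $(t'-t)|w_0|^a$, then $R(Z,\chi)\in D_{t'}$. On this connected set $\rho\circ(\id+x)=0$, so $|Lx|\le C\|x\|_{t'}^2$ by Taylor's formula. The same argument applies to $\tilde Lx$. The Cauchy estimates now bound $\ell$, and Proposition \ref{ode}(2), used with an intermediate radius, gives
\[
\|x\|_t\le|w_0|^{-c}(t'-t)^{-c}\|x\|_{t'}^2 .
\]
Take $t_k=\frac12+2^{-k-1}$ and $e_k=|w_0|^{-c}2^{c(k+3)}\|x\|_{t_k}$. Then $e_{k+1}\le e_k^2$. For $c_1=c+1$ and small $w_0$ we have $e_0<1$. Hence $\|x\|_{1/2}=0$.
\end{proof}

\begin{theorem}\label{exp}
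The time one flow defines a bijection $\exp\colon\n_\theta\to\G_\theta$. Thus $\G_\theta$ is a simply connected nilpotent Lie group.
\end{theorem}

\begin{proof}
The flow of a flat symmetry exists up to time one near $w=0$, and it lies in $\G_\theta$.

Conversely, let $g\in\G_\theta$. Choose admissible polydiscs $B\Subset B'$ such that $g-\id$ is flat on the product of $B'$ and a sector. Let $w_0$ be a small point of a narrower sector $V$. For $\xi\in\C^s$ let $x_\xi$ be the symmetry with $y[x_\xi](w_0)=\xi$.

Fix a large $k$, put $\eta=|w_0|^k$, and let $|\xi|\le\eta$. In what follows $c$ does not depend on $k$, while $w_0$ is small in terms of $k$. By \eqref{comp}, $|x_\xi|\le|w_0|^{-c}\eta$ on $B'\times D_4$. So the flow of $x_\xi$ is defined on a slightly smaller set, and by the Cauchy estimates
\[
\exp(\pm x_\xi)=\id\pm x_\xi+O(|w_0|^{-c}\eta^2).
\]
Since $g-\id=O(\eta^2)$, the map $g_\xi=\exp(-x_\xi)\circ g$ is defined near $\bar B\times D_1$ and preserves $\M$. By \eqref{comp},
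\begin{align}
y[g_\xi-\id](w_0)&=-\xi+O(|w_0|^{-c}\eta^2),\label{e1}\\
y[\exp(x_\xi)-\id](w_0)&=\xi+O(|w_0|^{-c}\eta^2).\label{e2}
\end{align}
Let $k\ge k_0$, where $k_0>c+c_1+1$. By \eqref{e1} and Brouwer's theorem, $y[g_\xi-\id](w_0)=0$ for some $|\xi|\le\eta$. Lemma \ref{uniq} then gives $g=\exp(x_\xi)$ near $B\times\{w_0\}$.

The map \eqref{e2} is holomorphic in $\xi$. By the Cauchy estimates it is injective on the ball $|\xi|\le\eta/2$. Hence there is at most one symmetry $x$ such that
\begin{equation}\label{e3}
g=\exp x\ \text{ near }(0,w_0),\qquad|y[x](w_0)|<\tfrac12|w_0|^{k_0}.
\end{equation}
Using $k=k_0+1$, we see that there is exactly one for every small $w_0\in V$. For fixed $x$ the conditions \eqref{e3} are open in $w_0$. So $x$ is locally constant in $w_0$, and hence independent of it. Using arbitrarily large $k$, we get $|y[x](w)|\le|w|^k$ for small $w\in V$. Thus $x\in\n_\theta$ and $g=\exp x$.

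The uniqueness in \eqref{e3} also shows that $\exp$ is injective. By Lemma \ref{nil}, the composition of these flows is given by a finite Campbell--Hausdorff series, which proves the last statement.
\end{proof}

The sums constructed in Section 4 need not be real, because $\theta=0$ or $\theta=\pi$ may be a singular direction. They can now be corrected.

\begin{corollary}\label{realsum}
At $\theta=0$ and at $\theta=\pi$ there are real sectorial equivalences with expansion $\hat h$.
\end{corollary}

\begin{proof}
Take $h$ from Theorem \ref{sect}. The expansion of $\sigma h$ is also $\hat h$, so $\sigma h=h\circ\exp x$ with $x\in\n_\theta$. Applying $\sigma$ again gives $\sigma x=-x$. Then $h_1=h\circ\exp(x/2)$ satisfies
\[
\sigma h_1=h\circ\exp(x)\circ\exp(-x/2)=h_1 .\qedhere
\]
\end{proof}

\section{Stokes data}

Fix $\theta_j$, $I_j$, $\bZ$ and $\bC$ as in the introduction. By Theorem \ref{exp}, $\G$ is constant on each $I_j$, and $\G(I_j)=\exp\n(I_j)$ contains $\G_{\theta_j}$ and $\G_{\theta_{j+1}}$ as Lie subgroups. So the action of $\bC$ on $\bZ$ is well defined and smooth.

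Let $(M',\hat H)$ be a marked hypersurface. The sectorial equivalences with expansion $\hat h$ form a sheaf on the circle, which by Theorem \ref{sect} is locally isomorphic to $\G$. It is therefore constant on each $I_j$, and a germ at $\theta_j$ extends over the adjacent arcs. Choose germs $h_j$ at $\theta_j$, $0\le j\le p$, with $h_0$ and $h_p$ real, and put
\[
g_j=h_j^{-1}\circ h_{j+1}\in\G(I_j),\qquad0\le j<p .
\]
The other choices are $h_j\circ c_j$ with $(c_j)\in\bC$.

\begin{definition}
The class of $(g_j)$ in $\bZ/\bC$ is called the \emph{Stokes data} of $(M',\hat H)$.
\end{definition}

We extend the notation to the whole circle, with indices modulo $2p$, by
\begin{equation}\label{refl}
\theta_{-j}=-\theta_j,\qquad h_{-j}=\sigma h_j,\qquad g_{-j-1}=(\sigma g_j)^{-1}.
\end{equation}
Then $h_{j+1}=h_j\circ g_j$ for all $j$.

\begin{lemma}\label{inj}
Two marked hypersurfaces are equivalent if and only if they have the same Stokes data.
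\end{lemma}

\begin{proof}
If $\phi=\hat H''\circ(\hat H')^{-1}$ converges, we may take $h''_j=(\phi,\bar\phi)\circ h'_j$, and the $g_j$ are unchanged. In particular, the data do not depend on the target coordinates.

Conversely, if the data agree, we can choose $h'_j$ and $h''_j$ with the same $g_j$. The maps $h''_j\circ(h'_j)^{-1}$ then agree on all the arcs of the circle. By the gluing principle their common expansion converges.
\end{proof}

\begin{lemma}\label{real}
Every $(g_j)\in\bZ$ arises from a marked hypersurface.
\end{lemma}

\begin{proof}
Extend $(g_j)$ by \eqref{refl}, and write $g_j=(G_j,\tilde G_j)$. Let $\omega_j$ be the midpoint of $I_j$. On a sector slightly larger than $\omega_{j-1}\le\arg w\le\omega_j$ put
\[
\phi_j=\id+\psi_j(\arg w)\,(G_{j-1}-\id),
\]
where $\psi_j$ is smooth, has compact support in $I_{j-1}$, and equals $1$ near $\omega_{j-1}$. The maps $\phi_j$ agree with the identity to infinite order along $w=0$. Near the direction $\omega_j$ we have $\phi_j=\id$ and $\phi_{j+1}=G_j$.

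Let $J_0$ be the standard complex structure. The structures $(\phi_j)_*J_0$ equal $J_0$ near the directions $\omega_{j-1}$ and $\omega_j$. So they fit together into a smooth almost complex structure $J$ near $0\in\C^N$, with $J-J_0$ flat along $w=0$. It is integrable for $w\ne0$, hence everywhere.

Let $\Psi$ be a $J$-holomorphic chart at $0$, given by the Newlander--Nirenberg theorem. As $\{w=0\}$ is a $J$-complex hypersurface, we may assume that $\Psi$ preserves it and is tangent to the identity at $0$. The maps $H_j=\Psi\circ\phi_j$ are holomorphic, and smooth up to $w=0$. Hence they are sectorial maps with a common expansion $\hat H$, and $H_{j+1}=H_j\circ G_j$ near $\omega_j$.

Put $\tilde H_j=\bar H_{-j}$ and $h_j=(H_j,\tilde H_j)$. By \eqref{refl}, $\tilde H_{j+1}=\tilde H_j\circ\tilde G_j$. Thus $h_{j+1}=h_j\circ g_j$ near $\omega_j$, and $h_0$ and $h_p$ are real.

It remains to construct $M'$. Let $\tilde F_j$ denote the first $n$ components of $\tilde H_j$. The map
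\[
(Z,\chi)\mapsto\big(H_j(Z),\tilde F_j(\chi,R(Z,\chi))\big)
\]
is a sectorial map in the variables $((z,\chi),w)$, so it is invertible. Hence $h_j(\M)$ is the graph $\tau=R'_j(Z,\chi)$ of a sectorial function. Since $g_j$ preserves $\M$, we have $R'_j=R'_{j+1}$ near $\omega_j$. By the gluing principle, the $R'_j$ define a convergent series $R'$.

The formal pair $(\hat H,\bar{\hat H})$ maps $\M$ onto $\{\tau=R'\}$. Therefore this set is invariant under $(Z,\zeta)\mapsto(\bar\zeta,\bar Z)$, and it is the complexification of a real-analytic hypersurface $M'$. The marked hypersurface $(M',\hat H)$ gives the prescribed $(g_j)$.
\end{proof}

\section{Pseudoconvex examples}

For $k\ge1$ let $M_k\subset\C^{n+1}$ be given by
\[
\bar w=w\big(1+2iw^k\arcsin|z|^2\big)^{-1/k}.
\]
This is the branch through $\{z=0,\ \Im w=0\}$ of the real equation
\[
\Im\psi=\arcsin|z|^2,\qquad\psi=-w^{-k}.
\]
It is in normal coordinates, and $m=k+1$. The map $(z,w)\mapsto(z^*,w^*)=(ze^{\psi/2},e^\psi)$ is locally biholomorphic for $w\ne0$, and it sends $M_k$ into the hyperquadric $\Im w^*=|z^*|^2$. Spherical hypersurfaces of this kind also underlie the examples of \cite{KS}.

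\begin{proposition}
We have $\irr(M_k)=(4n+2)k$. If $k$ is odd, then $M_k$ is pseudoconvex.
\end{proposition}

\begin{proof}
The symmetries of $M_k$ on a sector are the pullbacks of the complexified symmetries of the hyperquadric. With the weights $\frac12$ for $z^*$ and $1$ for $w^*$, the latter form the graded algebra
\[
\mathfrak g_{-1}\oplus\mathfrak g_{-1/2}\oplus\mathfrak g_0\oplus\mathfrak g_{1/2}\oplus\mathfrak g_1 ,
\]
whose components have dimensions $1,\ 2n,\ n^2+1,\ 2n,\ 1$. In the coordinates $(z,\psi)$, a field of weight $\nu$ is $e^{\nu\psi}$ times a field whose coefficients are polynomials in $z$. Moreover, $\d_\psi=k^{-1}w^{k+1}\d_w$. Hence the exponents are the functions $\nu\psi$, and $4n+2$ of them are nonzero, each of degree $k$.

The Levi form is definite on both components of $M_k\setminus\{w=0\}$. Its sign can be read at $z=0$, where
\[
\Im w=k^{-1}(\operatorname{Re}w)^{k+1}|z|^2+O(|z|^4).
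\]
For odd $k$ the two signs agree.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T1}]
The bijection is given by Lemmas \ref{inj} and \ref{real}.

Suppose that $(c_j)\in\bC$ fixes $(g_j)\in\bZ$. Realize $(g_j)$ by maps $h_j$ as in Lemma \ref{real}, and put $c_{-j}=\sigma c_j$. The maps $h_j\circ c_j\circ h_j^{-1}$ agree on all the arcs, and their expansion is the identity. By the gluing principle they equal the identity. Hence the action is free.

Since $\sigma$ maps $\n_\theta$ onto $\n_{-\theta}$, we have
\[
\dim_\R\bZ-\dim_\R\bC=\sum_{j\bmod2p}\big(\dim_\C\n(I_j)-\dim_\C\n_{\theta_j}\big).
\]
Passing to the $e$-fold cover of the circle, on which the $q_i$ are single valued, multiplies this sum by $e$. On the cover, the directions in which the leading term of $q_i$ has negative real part form $e\deg_{1/w}q_i$ disjoint open arcs. Each of them contains one more of the arcs $I_j$ than of the points $\theta_j$, so it contributes $1$ to the sum. The difference of the dimensions is therefore $\sum\deg_{1/w}q_i=\irr(M)$.
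\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
A formal equivalence $\hat H\colon M\to M'$ converges exactly when $(M',\hat H)$ is equivalent to $(M,\id)$. If $\irr(M)=0$, then all $q_i$ vanish, so $\n=0$ and $\bZ$ is a point. If $\irr(M)>0$, then $\dim\bC<\dim\bZ$, so the action is not transitive. The first statement now follows from Theorem \ref{T1}.

On a sector around $\theta=0$ or $\theta=\pi$, the symmetries fixed by $\sigma$ form a real vector space of dimension $s$. They are infinitesimal automorphisms of $M$. Restriction to a point $Z\in M$ over this sector is injective, and every $Z\in M$ near $0$ with $w\neq0$ lies over one of the two sectors. Hence $s\le\dim\aut(M,Z)$, and the inequality follows from Lemma \ref{deg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $M$ is of finite type, the formal equivalence converges by \cite{Mir}. Otherwise, let $(H_0,\bar H_0)$ and $(H_\pi,\bar H_\pi)$ be the real sectorial equivalences given by Corollary \ref{realsum}.

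On $M$ we have $|\Im w|\le C|z|^2|w|$. So near $0$ the two components of $M\setminus\{w=0\}$ lie in the domains of $H_0$ and $H_\pi$, respectively. Setting $\chi=\bar z$ in \eqref{E} shows that they are mapped into $M'$.

The two maps have the same expansion, so all their derivatives have the same limits on $\{w=0\}$. Together they define a $C^\infty$ map $M\to M'$ with Taylor series $\hat H$. It is CR for $w\ne0$, hence everywhere, and its differential at $0$ is invertible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
By Theorem \ref{T3}, the formal equivalence is the Taylor series of a smooth CR diffeomorphism. By the theorem of Baouendi, Huang and Rothschild \cite{BHR}, a smooth CR diffeomorphism between holomorphically nondegenerate real-algebraic hypersurfaces extends holomorphically. Hence the series converges.
\end{proof}

\begin{thebibliography}{BER00}

\bibitem[A]{A} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.

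\bibitem[Ba]{Ba} W. Balser, \emph{Formal power series and linear systems of meromorphic ordinary differential equations}, Springer, 2000.

\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem[BER00]{BER00} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Convergence and finite determination of formal CR mappings}, J. Amer. Math. Soc. 13 (2000), 697--723.

\bibitem[BHR]{BHR} M. S. Baouendi, X. Huang, L. P. Rothschild, \emph{Regularity of CR mappings between algebraic hypersurfaces}, Invent. Math. 125 (1996), 13--36.

\bibitem[Br]{Br} B. L. J. Braaksma, \emph{Multisummability of formal power series solutions of nonlinear meromorphic differential equations}, Ann. Inst. Fourier 42 (1992), 517--540.

\bibitem[CM]{CM} S. S. Chern, J. K. Moser, \emph{Real hypersurfaces in complex manifolds}, Acta Math. 133 (1974), 219--271.

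\bibitem[EKL]{EKL} P. Ebenfelt, I. Kossovskiy, B. Lamel, \emph{The equivalence theory for infinite type hypersurfaces in $\C^2$}, arXiv:1811.01649.

\bibitem[H]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[JL]{JL} R. Juhlin, B. Lamel, \emph{On maps between nonminimal hypersurfaces}, Math. Z. 273 (2013), 515--537.

\bibitem[KK]{KK} S.-Y. Kim, M. Kol\'a\v r, \emph{Infinitesimal symmetries of weakly pseudoconvex manifolds}, arXiv preprint, 2019.

\bibitem[K]{K} M. Kol\'a\v r, \emph{Normal forms for hypersurfaces of finite type in $\C^2$}, Math. Res. Lett. 12 (2005), 897--910.

\bibitem[KKZ]{KKZ} M. Kol\'a\v r, I. Kossovskiy, D. Zaitsev, \emph{Normal forms in Cauchy--Riemann geometry}, Contemp. Math. 681 (2017); arXiv:1606.08091.

\bibitem[KMZ]{KMZ} M. Kol\'a\v r, F. Meylan, D. Zaitsev, \emph{Chern--Moser operators and polynomial models in CR geometry}, Adv. Math. 263 (2014), 321--356.

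\bibitem[KLS]{KLS} I. Kossovskiy, B. Lamel, L. Stolovitch, \emph{Equivalence of three-dimensional Cauchy--Riemann manifolds and multisummability theory}, Adv. Math. 397 (2022).

\bibitem[KS]{KS} I. Kossovskiy, R. Shafikov, \emph{Divergent CR-equivalences and meromorphic differential equations}, J. Eur. Math. Soc. 18 (2016), 2785--2819.

\bibitem[Ma]{Ma} B. Malgrange, \emph{Travaux d'\'Ecalle et de Martinet--Ramis sur les syst\`emes dynamiques}, S\'eminaire Bourbaki, Ast\'erisque 92--93 (1982), 59--73.

\bibitem[MR]{MR} B. Malgrange, J.-P. Ramis, \emph{Fonctions multisommables}, Ann. Inst. Fourier 42 (1992), 353--368.

\bibitem[Mi]{Mir} N. Mir, \emph{Formal biholomorphic maps of real analytic hypersurfaces}, Math. Res. Lett. 7 (2000), 343--359.

\bibitem[S]{Si} Y. Sibuya, \emph{Linear differential equations in the complex domain: problems of analytic continuation}, Amer. Math. Soc., 1990.

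\end{thebibliography}

\end{document}
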